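\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,indentfirst}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{conv}[prop]{Convention}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
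\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}

\title{The Rohlin--Sinai Theorem\\ for Non-Amenable Continuous Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We define entropy for actions of unimodular locally compact groups by marking random cross-sections, and show that free actions of completely positive entropy have countable Lebesgue spectrum. If the group has a cocompact amenable subgroup, as every connected Lie group does, these actions are also uniformly mixing. This carries Avni's solution of Thouvenot's conjecture over to semisimple groups. We also characterize uniform mixing: an action of $\SL_2(\bR)$, for example, is uniformly mixing if and only if its horocycle flow is a Kolmogorov flow.
\end{abstract}

\section{Introduction}

\subsection{Kolmogorov Systems}

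Suppose that a probability-preserving transformation gives positive entropy to every non-trivial partition. Rohlin and Sinai \cite{RS} showed that it is then very random, in two different senses. Widely spaced copies of a partition are almost independent, no matter how many copies are taken, and the spectrum is countable Lebesgue.

Both conclusions make sense for an action of any locally compact group $G$ on a probability space $(X,m)$. For a function or a partition $P$ of $X$, write $P_g(x)=P(g^{-1}x)$, and put $P^F=\bigvee_{g\in F}P_g$ for finite $F\subset G$. Call $F$ {\em $K$-separated} if $g^{-1}h\notin K$ whenever $g,h$ are distinct elements of $F$.

\begin{defn}
The action is {\em uniformly mixing} if for every finite partition $P$ and every $\ep>0$ there is a compact $K\subset G$ such that all finite $K$-separated sets $F$ satisfy
\[
H(P^F)\geq |F|\,(H(P)-\ep).
\]
It has {\em countable Lebesgue spectrum} if $L_2(X)\ominus\bC$ is isomorphic to $L_2(G)^{\oplus\infty}$, the sum of countably many copies of the regular representation.
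\end{defn}

For countable amenable groups, completely positive entropy (CPE) implies uniform mixing by a theorem of Rudolph and Weiss \cite{RW}, and countable Lebesgue spectrum by a theorem of Dooley and Golodets \cite{DG1}. Thouvenot conjectured that the same is true for continuous groups. Avni \cite[Theorem 1.3]{Av} proved this for the amenable groups of zero self entropy in the sense of \cite{OW}, a class containing the nilpotent Lie groups; see also \cite{DG2}.

Less is known without amenability. For countable groups, the spectral half of the theorem was extended to sofic entropy and to Rohlin entropy by Hayes \cite{H} and Seward \cite{S2}. Austin and Burton \cite{AB} showed that a form of uniform mixing implies completely positive sofic entropy, which is the opposite implication to that of Rudolph and Weiss. Sofic entropy has been defined for locally compact groups \cite{Si,B}, and Liu \cite{L} recently showed that Poisson actions are CPE in that theory. We know of no earlier proof of the mixing half for a non-amenable group, nor of the spectral half for a non-amenable connected group.

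\subsection{Main Results}

The aim of this article is to prove both halves for all connected unimodular Lie groups, and in particular for $\SL_n(\bR)$.

We first need a notion of entropy. Scatter points on $G$ according to a Poisson process that is independent of $X$. On each point write a mark, computed from $x\in X$ and from the process by an equivariant rule. The entropy $h(G,P)$ of a partition $P$ is the least amount of information per unit volume that the marks must carry in order to reconstruct $P$. The precise definition is in Section \ref{sec:codes}. It combines the point of view of \cite{Av}, where entropy is computed on a cross-section relative to the orbit structure, with Seward's outer Rohlin entropy \cite{S1,S2}. The action is {\em CPE} if $h(G,P)>0$ for every non-trivial $P$.

\begin{thm}\label{thm:main}
Let $G$ be a non-compact, unimodular, locally compact second countable group, and let $X$ be a CPE action of $G$.
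\begin{enumerate}
\item If $G$ has a closed cocompact amenable subgroup, then the action is uniformly mixing.
\item If the action is free, then it has countable Lebesgue spectrum.
\end{enumerate}
\end{thm}

A closed cocompact amenable subgroup exists in every almost connected group, in the group of points of every linear algebraic group over a local field, and in the automorphism group of a regular tree. The second part needs no such subgroup. The first part says nothing about non-amenable discrete groups.

There are many CPE actions. Those covered by \cite[Theorem 1.3]{Av} are CPE in our sense (Proposition \ref{prop:amenable}), and so are the Poisson actions of semisimple groups (Proposition \ref{prop:poisson}). We do not compare $h(G,P)$ with the sofic entropy of \cite{Si,B}.

The proof also tells exactly which actions are uniformly mixing. The criterion involves only the entropy of an amenable subgroup, and $G$ need not be unimodular.

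\begin{thm}\label{thm:criterion}
Let $G$ be a non-compact, locally compact second countable group, and let $B$ be a closed cocompact amenable subgroup of $G$. Assume that the modular function of $B$ has closed image in $\bR_{>0}$, and let $N$ be its kernel. Then an action of $G$ is uniformly mixing if and only if its restriction to $N$ is CPE.
\end{thm}

If $G$ is a connected semisimple Lie group with finite center, we may take for $B$ the solvable part of an Iwasawa decomposition. In rank one, $N$ is then the horospherical subgroup. Thus an action of $\SL_2(\bR)$ is uniformly mixing if and only if its horocycle flow is a Kolmogorov flow.

\subsection{Organization}

Here is an outline of the arguments, and of the sources of the ideas in them.

A separated subset of $G$ lies within bounded distance of a separated subset of $B$. The group $B$ is amenable but usually not unimodular, so its cross-sections carry no invariant measure. In Section \ref{sec:erg} we cut a Poisson process on $B$ into slabs, according to the modular function. On a slab there is an invariant measure, and by \cite{CFW} its points form the orbit of a single transformation. Reducing to one transformation in this way is the method of \cite{RW} and \cite{Av}. The slabs that lie above a given one are exponentially sparse, so they carry little information about it. It follows that the whole remote past of a point has small entropy. Poisson processes are used as universal cross-sections in \cite{AM}. Modular slabs for amenable boundary actions appear in the ergodic theorems of Bowen and Nevo \cite{BN}, and the subgroup $N$ is central to \cite{FMW}.

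Section \ref{sec:ent} defines entropy and the Pinsker sigma-algebra. Its main tool is an averaging lemma. The remote past is a sigma-algebra of an extension of $X$, and the lemma turns its small entropy into zero entropy for $G$ on $X$ itself.

Section \ref{sec:cpe} proves the two theorems. The spectral statement is proved by linear filtering. Convolution of a function with a kernel of small $L_2$ norm can be estimated from very sparse samples, so it has small entropy. A singular part of the spectrum supplies such kernels, much as in \cite{H}. We show that a part of finite multiplicity supplies them too, once a cross-section has been colored at random, as in \cite{AW}. Unlike \cite{S2}, this argument makes no use of a Sinai factor theorem.

\section{Ergodic Theory for Poisson Cross Sections}\label{sec:erg}

\subsection{Poisson Processes}

\begin{conv}
Groups are locally compact and second countable, and $\la$ is a left Haar measure. Actions are measurable and preserve a standard probability measure. Partitions are finite and are identified with finite-valued functions; $|P|$ is the number of parts of $P$. For $\phi\in C_c(G)$ and $f\in L_2(X)$ we write $\pi(\phi)f=\int\phi(g)f_g\,d\la(g)$. We use freely that $g\mapsto f_g$ is continuous in $L_2(X)$, and hence that $H(P_g|P)\to0$ as $g\to1$.
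\end{conv}

We need two facts about a Poisson process $y$ with intensity measure $\Lambda$; see \cite[Chapter 4]{LP}. First, for $h\in L_1(\Lambda)\cap L_2(\Lambda)$,
\begin{equation}\label{eq:variance}
\sum_{p\in y}h(p)\quad\text{has mean}\quad\int h\,d\Lambda\quad\text{and variance}\quad\int|h|^2\,d\Lambda .
\end{equation}
Second, for $h\geq0$ there is the Mecke formula
\[
\bE\sum_{p\in y}h(p,y)=\int\bE\, h(p,y\cup\{p\})\,d\Lambda(p).
\]

The {\em Poisson process of intensity $t$} on a group $G$ is the Poisson process on $G\times[0,1]$ with intensity measure $t\la\times\mathrm{Leb}$. The second coordinate of a point is its {\em label}. Any standard probability space may serve as the space of labels. Left translation preserves the law of the process. The labels are almost surely distinct, so this action of $G$ is free. We call it a {\em Poisson action}.

\subsection{Slabs}\label{sec:slabs}

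Let $B$ be an amenable group that is neither compact nor discrete. Let $\ell:B\to\bR$ be the continuous homomorphism determined by
\[
\int h(g^{-1})\,d\la(g)=\int h(g)\,e^{\ell(g)}\,d\la(g).
\]
Up to sign, it is the logarithm of the modular function. We think of $\ell$ as height.

Let $y$ be the Poisson process of intensity $t$ on $B$. There is at most one point over each $g\in B$, and we write $g\in y$ if there is one. The set $Y$ of configurations with $1\in y$ is a cross-section of the Poisson action. Let $\nu$ be the probability measure on $Y$ obtained by adding to the process a point at $1$ with a uniform label. The Mecke formula gives, for $h\geq 0$ and Borel $A\subset B$,
\begin{align}
\bE\sum_{g\in y\cap A}h(g^{-1}y)&=t\la(A)\int h\,d\nu,\label{eq:palm}\\
\int\sum_{g\in y}h(g^{-1}y,g^{-1})\,d\nu(y)&=\int\sum_{g\in y}h(y,g)\,e^{\ell(g)}\,d\nu(y).\label{eq:transport}
\end{align}
Define an equivalence relation $\cR$ on $Y\times\bR$ by
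\[
(y,u)\ \cR\ (g^{-1}y,\,u+\ell(g))\qquad(g\in y).
\]
By (\ref{eq:transport}), $\cR$ preserves the measure $\nu\times e^{-u}du$.

Fix a positive integer $L$. The {\em slab} is $Z=Y\times[0,L)$, with the probability measure $\nu_Z=\nu\times e^{-u}du/(1-e^{-L})$. For $z=(y,u)\in Z$, say that a point $g\in y$ is {\em above the slab} if $u+\ell(g)\geq L$.

\begin{lem}\label{lem:T}
There is an aperiodic measure-preserving transformation $T$ of $(Z,\nu_Z)$ whose orbits are the classes of $\cR|_Z$.
\end{lem}

\begin{proof}
The relation induced on a cross-section by a free action of an amenable group is hyperfinite \cite{CFW}. Each class of $\cR$ projects bijectively onto a class of this relation on $Y$. Hence $\cR$ and $\cR|_Z$ are hyperfinite.

It remains to see that the classes of $\cR|_Z$ are infinite. For this it suffices that $W=\{|\ell|<\de\}$ have infinite Haar measure for each $\de>0$. If $\ell=0$ then $W=B$, which is not compact. Otherwise $W$ is a non-empty open set, invariant under conjugation, and some conjugation multiplies Haar measure by a constant other than $1$. So $\la(W)=\infty$ in both cases.
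\end{proof}

For $z=(y,u)$, let $\al_j(z)\in y$ be the point such that
\[
T^jz=\big(\al_j(z)^{-1}y,\ u+\ell(\al_j(z))\big).
\]

Now let $B$ act on $(X,m)$, and let $P$ be a partition of $X$. The transformation $\hat T(x,z)=(\al_1(z)^{-1}x,Tz)$ preserves $m\times\nu_Z$. We use the following sigma-algebras on $X\times Z$:
\begin{itemize}
\item $\cZ$ is generated by $z$.
\item $\cA$ is generated by $z$ and the values $P_g(x)$ at the points $g$ above the slab.
\item $\cG_r$ is generated by $\cA$ and the values $P_{\al_{-j}(z)}(x)$, $j\geq r$.
\item $\cT=\bigcap_r\cG_r$. This is the {\em remote past}.
\end{itemize}
The sigma-algebras $\cZ$, $\cA$ and $\cT$ are $\hat T$-invariant.

\begin{lem}\label{lem:past}
Every finite-valued $\cT$-measurable function $\psi$ satisfies
\[
h(\hat T,\psi\,|\,\cZ)\leq\frac{e^{-L}}{1-e^{-L}}\log|P| .
\]
\end{lem}

\begin{proof}
We first show that $h(\hat T,\psi|\cA)=0$. Let $\cE$ be generated by $\cA$ and all the translates of $\psi$. Then $\cA\subset\cE\subset\cG_1$, so
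\[
h(\hat T,P|\cE)=H(P|\cG_1)=h(\hat T,P|\cA)=h(\hat T,P\vee\psi|\cA).
\]
By the addition formula, the right side equals $h(\hat T,\psi|\cA)+h(\hat T,P|\cE)$. This gives the claim.

Next let $Z^+$ be the set of points of $Y\times[L,\infty)$ whose $\cR$-class meets $Z$. Its measure is at most $e^{-L}$. Choose a measurable map $a:Z^+\to Z$ that sends each point to an equivalent one. Since $\cR$ preserves the measure,
\[
\int|a^{-1}(z)|\,d\nu_Z(z)\leq\frac{e^{-L}}{1-e^{-L}}.
\]
Each element of $a^{-1}(z)$ corresponds to a point $g$ above the slab. Let $\xi(x,z)$ be the list of the values $P_g(x)$ at these points, in the order of their labels. Then $\cA$ is generated by $\cZ$ and the translates of $\xi$. Therefore
\[
h(\hat T,\psi|\cZ)\leq H(\xi|\cZ)+h(\hat T,\psi|\cA)\leq\log|P|\int|a^{-1}(z)|\,d\nu_Z(z).\qedhere
\]
\end{proof}

\section{Entropy Theory}\label{sec:ent}

\subsection{Codes and the Pinsker Sigma-Algebra}\label{sec:codes}

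In this subsection $G$ is a unimodular group acting on $(X,m)$.

\begin{defn}
A {\em code} consists of a Poisson process $y$ on $G$ of some intensity $t$, independent of $x\in X$, and a measurable function $\be(x,y,\theta)$ with countably many values. The {\em mark} of a point $(g,\theta)\in y$ is $\be(g^{-1}x,g^{-1}y,\theta)$. The {\em rate} of the code is
\[
t\int_0^1\bE\,H\big(\be(\,\cdot\,,y\cup\{(1,\theta)\},\theta)\big)\,d\theta,
\]
where the entropy is taken over $X$ and the expectation over $y$. A function of $(x,y)$ is {\em observable} if it depends only on $y$ and the marks.
\end{defn}

By subadditivity of entropy and the Mecke formula, for Borel $A\subset G$,
\begin{equation}\label{eq:rate}
H(\text{the marks of the points over }A\mid y)\leq\text{rate}\cdot\la(A).
\end{equation}
Two codes can be run together. We superpose independent copies of their Poisson processes, and record in the label which process a point came from. The rates add.

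\begin{defn}
Let $P$ be a partition of $X$. Let $h^\ep(G,P)$ be the infimum of the rates of codes for which some observable partition agrees with $P$ with probability at least $1-\ep$. The {\em entropy} of $P$ is $h(G,P)=\sup_{\ep>0}h^\ep(G,P)$.
\end{defn}

Consider the functions $f\in L_2(X)$ with the following property: for every $\ep>0$ there are a code of rate less than $\ep$ and an observable function at $L_2$ distance less than $\ep$ from $f$. They form a closed $G$-invariant subspace. It contains the constants, and it is closed under complex conjugation and under taking the maximum of two real functions. So it equals $L_2(\Pi)$ for an invariant sigma-algebra $\Pi=\Pi(G)$, the {\em Pinsker sigma-algebra}. We have $h(G,P)=0$ if and only if $P$ is $\Pi$-measurable. In particular, the action is CPE if and only if $\Pi$ is trivial.

\subsection{Averaging Lemma}

Let $A$ be a group acting on $X$. A {\em cluster} in $A$ is a random list of triples
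\[
(g_j,w_j,f^j),\qquad 0\leq j<n,
\]
depending measurably on a label $\theta$. Here $g_j\in A$, $w_j\in[0,1]$, and $f^j$ is a function on $X$ with values in a fixed finite subset of $[0,1]^d$. Assume that $\om=\bE\sum_jw_j$ is positive. The {\em mean} and the {\em cost} of the cluster are
\[
\bar f=\frac1\om\,\bE\sum_jw_jf^j,\qquad\eta=\frac1\om\,\bE\,H\Big(\bigvee_j(f^j)_{g_j}\Big).
\]
Its {\em overlap} on a compact set $C\subset A$ is
\[
c(C)=\frac1\om\,\bE\sum_{i,j}w_iw_j\,1_C(g_i^{-1}g_j).
\]

\begin{lem}\label{lem:average}
Let $N$ be a closed, normal, unimodular subgroup of $A$. Suppose that a sequence of clusters in $A$ has the following properties.
\begin{enumerate}
\item The costs tend to $0$.
\item The overlaps on each compact set are bounded.
\item The images in $A/N$ of all the elements $g_j$ lie in one compact set.
\item The means converge weakly in $L_2(X)$ to a function $f$.
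\end{enumerate}
Then $f$ is $\Pi(N)$-measurable.
\end{lem}

\begin{proof}
We may treat each of the $d$ coordinates separately. Let $\rho$ be a right Haar measure on $A$. Choose a Borel section $\sigma:A/N\to A$ and right Haar measures on $N$ and $A/N$, such that $\rho$ is the image of $dh\,da$ under $(h,a)\mapsto h\sigma(a)$.

Fix $\phi\in C_c(A)$, and put $Uf=\int\phi(\gamma)f_\gamma\,d\rho(\gamma)$. Let $C=(\supp\phi)^{-1}\supp\phi$, and let $c$ bound the overlaps on $C$. By the third property there is a compact $E\subset A/N$, of measure $|E|>0$, such that $\phi(\gamma g_j)\neq0$ implies $\gamma N\in E$.

Take one of the clusters and a number $M>0$. Consider the Poisson process of triples $(h,a,\theta)$, with $h\in N$ and $a\in E$, whose intensity measure is $(M/\om)\,dh\,da\,d\theta$. This is a Poisson process on $N$ with labels $(a,\theta)$. Write $\gamma=h\sigma(a)$, and mark the point by the list of values $f^j((\gamma g_j)^{-1}x)$, $0\leq j<n$. We obtain a code for $N$ of rate $M|E|\eta$. The function
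\[
\frac1M\sum_{(h,a,\theta)}\ \sum_jw_j\,\phi(\gamma g_j)\,f^j\big((\gamma g_j)^{-1}x\big)
\]
is observable. By (\ref{eq:variance}) and the right invariance of $\rho$, its mean given $x$ is $U\bar f(x)$. Its variance given $x$ is at most
\[
\frac1{M\om}\,\bE\int\Big(\sum_jw_j|\phi(\gamma g_j)|\Big)^2d\rho(\gamma)\leq\frac cM\,\|\phi\|^2_{L_2(\rho)}.
\]

Given $\ep>0$, choose $M$ so that this bound is less than $\ep^2$. Pass to a subsequence of the clusters whose costs have sum less than $\ep/(M|E|)$. By Mazur's theorem, some finite convex combination of the corresponding functions $U\bar f$ is within $\ep$ of $Uf$. Running the finitely many codes together, we get a code of rate less than $\ep$ and an observable function within $2\ep$ of $Uf$. Hence $Uf$ is $\Pi(N)$-measurable. Let $\phi$ run through an approximate identity.
\end{proof}

\subsection{Examples}

\begin{prop}\label{prop:amenable}
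A uniformly mixing action of an amenable unimodular group is CPE.
\end{prop}

\begin{proof}
Suppose that $P$ is non-trivial and $h(G,P)=0$. Choose a compact symmetric neighborhood $K$ of $1$ such that $H(P^F)\geq|F|H(P)/2$ for all $K$-separated $F$. For every $\eta>0$ there are a code of rate less than $\eta$ and an observable partition $P'$ with $H(P|P')<H(P)/4$. By approximation, we may assume that $P'$ depends only on $y$ and the marks over a compact set $C$.

Choose a compact $A$ of positive measure with $\la(AC)\leq2\la(A)$, and a maximal $K$-separated subset $F\subset A$. Then $\la(A)\leq|F|\la(K)$. By (\ref{eq:rate}),
\[
\tfrac12|F|H(P)\leq H(P^F\,|\,y)\leq2\eta\la(A)+\tfrac14|F|H(P).
\]
So $H(P)\leq8\eta\la(K)$, which is false for small $\eta$.
\end{proof}

With Theorem \ref{thm:main}, this shows that CPE and uniform mixing are equivalent for non-compact amenable unimodular groups. For flows, CPE is therefore the usual Kolmogorov property.

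Every connected semisimple linear Lie group has a cocompact lattice \cite{Bo}, which is finitely generated and linear, hence residually finite. The next proposition applies to all these groups. Its proof is a counting argument of the kind used in \cite{K,AB}.

\begin{prop}\label{prop:poisson}
If $G$ has a residually finite lattice $\Gamma$, then the Poisson actions of $G$ are CPE.
\end{prop}

\begin{proof}
Write $G=\bigsqcup_{\gamma\in\Gamma}\gamma D$ with $\la(D)<\infty$. By restricting a Poisson process to the sets $\gamma D$, we view it as an independent, identically distributed field on $\Gamma$. This applies both to $x\in X$ and to the process $y$ of any code. Call a function {\em local} if it depends on finitely many coordinates of these fields.

Suppose that $P$ is non-trivial and $h(G,P)=0$. Choose a local partition $Q$ of $X$, depending on the coordinates in a finite set $W\subset\Gamma$, with $H(Q|P)<H(Q)/4$. Given $\eta>0$, take a code of rate less than $\eta/\la(D)$ and an observable partition $P'$ with $H(P|P')<H(Q)/4$. Let $b$ be the list of the marks over $D$. By (\ref{eq:rate}), $H(b|y)<\eta$. Approximating first $P'$ and then $b$, we find a finite-valued local function $b'$ with $H(b'|y)<\eta$, and a partition $P''$ with $H(Q|P'')<H(Q)/2$, where $P''$ is a function of finitely many translates of $b'$ and finitely many coordinates of $y$.

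Let $\bar\Gamma$ be a finite quotient of $\Gamma$ into which all the finite sets involved inject. Index the two fields by $\bar\Gamma$ instead of $\Gamma$, and evaluate $Q$, $b'$ and $P''$ at each of its elements. There is a set $F\subset\bar\Gamma$ with $|F|\geq|\bar\Gamma|/|W|^2$ such that the sets $aW$, $a\in F$, are disjoint. Then
\[
|F|H(Q)=H(Q^F\,|\,y)\leq|\bar\Gamma|\,\eta+\tfrac12|F|H(Q).
\]
So $H(Q)\leq2|W|^2\eta$, which is false for small $\eta$.
\end{proof}

\section{CPE Actions}\label{sec:cpe}

\subsection{Uniform Mixing}

In this subsection $G$ is a non-compact group acting on $X$, and $B$ is a closed cocompact amenable subgroup. Note that $B$ is not compact. We treat two cases together.
\begin{enumerate}
\item[(I)] $G$ is unimodular, and $\Pi_*=\Pi(G)$.
\item[(II)] $\ell(B)$ is closed, $N=\ker\ell$, and $\Pi_*=\Pi(N)$.
\end{enumerate}
In case (II) the group $N$ is unimodular, since the modular function of a closed normal subgroup is obtained by restriction. Moreover, $\ell$ identifies $B/N$ with a closed subgroup of $\bR$.

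\begin{prop}\label{prop:B}
For every partition $P$ and $\ep>0$ there is a compact $K\subset B$ with the following property. If $F\subset B$ is finite and $K$-separated, and $Q^f$ is a coarsening of $P$ for each $f\in F$, then
\[
H\Big(\bigvee_{f\in F}(Q^f)_f\Big)\geq\sum_{f\in F}H(Q^f|\Pi_*)-4\ep|F| .
\]
\end{prop}

\begin{proof}
Assume $|P|\geq2$. We may also assume that $B$ is not discrete. Otherwise we run the argument in $B\times\bR/\bZ$, acting through $B$, and project the clusters constructed below back to $B$.

Choose a compact neighborhood $V$ of $1$ in $B$ such that $H(Q_v|Q)<\ep$ for all $v\in V$ and all coarsenings $Q$ of $P$. Choose $t$ so large that
\begin{equation}\label{eq:t}
\log|P|<\ep\sqrt{t\la(V)} .
\end{equation}
For each $L$ we use the construction of Section \ref{sec:slabs} with this $t$. For a coarsening $Q$ of $P$ and $z\in Z$, put
\[
\Xi^Q_r(z)=H\big(Q\ \big|\ P_g,\text{ where $g$ is above the slab or }g=\al_{-j}(z),\ j\geq r\big).
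\]
This is increasing in $r$. For an integer $0\leq k<L$, let $\nu_k$ be the probability measure $\nu\times\mathrm{Leb}|_{[k,k+1)}$ on $Z$, and let
\[
e(L,k,Q)=\lim_{r\to\infty}\int\Xi^Q_r\,d\nu_k .
\]

\begin{lem}\label{lem:deep}
Along any sequence of pairs $(L,k)$ with $L-k\to\infty$, we have $\liminf e(L,k,Q)\geq H(Q|\Pi_*)$.
\end{lem}

\begin{proof}
For a probability vector $p$ indexed by the parts of $Q$, write $p[x]$ for its entry at the part containing $x$. Let $\psi^0(x,z)$ be the conditional distribution of $Q$ given $\cT$. Since $\cZ\subset\cT$, the reverse martingale theorem gives
\[
e(L,k,Q)=\iint-\log\psi^0(x,z)[x]\,dm\,d\nu_k .
\]
Fix $0<\de<1$. By rounding $(1-\de)\psi^0+\de/|Q|$, we obtain a finite-valued, $\cT$-measurable probability vector $\psi$ with $\psi\geq(1-\de)\psi^0+\de/(2|Q|)$ in every entry. Put $p_{L,k}(x)=\int\psi(x,z)\,d\nu_k(z)$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
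\int-\log p_{L,k}(x)[x]\,dm\leq e(L,k,Q)-\log(1-\de).
\end{equation}

We now exhibit $p_{L,k}$ as the mean of a cluster. Put $w(y,u)=e^{u-k-1}$ for $u\in[k,k+1)$, and $w(y,u)=0$ otherwise. Then $0\leq w\leq1$ and
\[
w\,\nu_Z=\frac{e^{-k-1}}{1-e^{-L}}\,\nu_k .
\]
By Lemma \ref{lem:past} there is an $n$ such that
\[
H\Big(\bigvee_{j=0}^{n-1}\psi\circ\hat T^j\ \Big|\ \cZ\Big)\leq2n\,\frac{e^{-L}}{1-e^{-L}}\log|P| .
\]
Take as label a point $z\in(Z,\nu_Z)$, and for $0\leq j<n$ put
\[
g_j=\al_j(z),\qquad w_j=w(T^jz),\qquad f^j=\psi(\,\cdot\,,T^jz).
\]
Since $T$ preserves $\nu_Z$, we have $\om=ne^{-k-1}/(1-e^{-L})$, and the mean of this cluster is $p_{L,k}$. Since $(f^j)_{g_j}(x)=\psi(\hat T^j(x,z))$, its cost is at most $2e^{k+1-L}\log|P|$, which tends to $0$. The elements $g_i^{-1}g_j$, for fixed $i$, are distinct points of the configuration of $T^iz$. So the overlap on a compact set $C$ is at most
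\[
\int|y\cap C\cap B|\,d\nu(y)\leq1+t\la(C\cap B).
\]

The elements $g_j$ with $w_j>0$ have heights that differ by at most $1$. Multiply all of them on the left by the inverse of the first one, and replace each triple with $w_j=0$ by $(1,0,0)$. This does not change the mean or the overlap, and does not increase the cost. Now $|\ell(g_j)|\leq1$ for all $j$. Hence the first three conditions of Lemma \ref{lem:average} hold, for the pair of groups $(G,G)$ in case (I), and for the pair $(B,N)$ in case (II).

Pass to a subsequence along which $e(L,k,Q)$ tends to its lower limit and $p_{L,k}$ converges weakly to some $p$. By Lemma \ref{lem:average}, $p$ is a $\Pi_*$-measurable probability vector. On vectors with entries at least $\de/(2|Q|)$, the left side of (\ref{eq:jensen}) is a convex and $L_2$-continuous functional, so it is weakly lower semicontinuous. Therefore
\[
H(Q|\Pi_*)\leq\int-\log p(x)[x]\,dm\leq\liminf e(L,k,Q)-\log(1-\de).
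\]
Let $\de\to0$.
\end{proof}

We return to the proposition. Let $\nu'=\frac1L\sum_k\nu_k$, the product of $\nu$ and the uniform distribution on $[0,L)$. There are finitely many coarsenings of $P$. By Lemma \ref{lem:deep}, we can fix first $L$ and then $r$ so that
\[
\int\Xi^Q_r\,d\nu'>H(Q|\Pi_*)-\ep\qquad\text{for every coarsening }Q.
\]
For a compact $C\subset B$ containing $1$, let $Z_0$ be the set of $z\in Z$ such that $\al_{-j}(z)\in C$ for all $0<j<r$. If $C$ is large enough, the functions $\Theta^Q=1_{Z_0}\Xi^Q_r$ satisfy
\begin{equation}\label{eq:Theta}
\int\Theta^Q\,d\nu'>H(Q|\Pi_*)-2\ep .
\end{equation}
Put $K=VCV^{-1}$, and let $F$ be $K$-separated. The sets $fV$, $f\in F$, are disjoint.

Sample a Poisson process $y$ of intensity $t$ on $B$, and an independent number $s$, uniform in $[0,L)$. For $g\in y$ write
\[
s+\ell(g)=i(g)L+u(g),\qquad i(g)\in\bZ,\quad u(g)\in[0,L),
\]
and put $z(g)=(g^{-1}y,u(g))$. As $g$ runs over the points with a given value of $i$, the elements $z(g)$ run over a $T$-orbit. Order the points of $y$ as follows: points with larger $i$ come first, and points with the same $i$ are ordered along their $T$-orbit. For each $f\in F$, let $n_f=|y\cap fV|$. If $n_f>0$, pick $g_f\in y\cap fV$ uniformly at random.

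Fix all these choices, and suppose that $z=z(g_f)$ lies in $Z_0$. An earlier point $g_{f'}$ cannot lie in $g_fC$, since then $f^{-1}f'$ would be in $K$. So $g_f^{-1}g_{f'}$ is either above the slab of $z$, or equal to $\al_{-j}(z)$ for some $j\geq r$. The chain rule, applied in our order, gives
\[
H\Big(\bigvee_{n_f>0}(Q^f)_{g_f}\Big)\geq\sum_{n_f>0}\Theta^{Q^f}(z(g_f)).
\]
By the choice of $V$, it follows that
\begin{equation}\label{eq:chain}
H\Big(\bigvee_{f\in F}(Q^f)_f\Big)\geq\sum_{n_f>0}\Theta^{Q^f}(z(g_f))-\ep|F| .
\end{equation}

It remains to take expectations. For each $g$ the number $u(g)$ is uniform in $[0,L)$, so (\ref{eq:palm}) gives
\[
\bE\,\frac1{t\la(V)}\sum_{g\in y\cap fV}\Theta^Q(z(g))=\int\Theta^Q\,d\nu' .
\]
The expectation of the term of $f$ in (\ref{eq:chain}) is the same expression, with $1/n_f$ in place of $1/(t\la(V))$ and $Q=Q^f$. Now $0\leq\Theta^Q\leq\log|P|$, and $n_f$ is a Poisson variable of mean $t\la(V)$. So the two expectations differ by at most
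\[
\log|P|\cdot\bE\Big|1-\frac{n_f}{t\la(V)}\Big|\leq\frac{\log|P|}{\sqrt{t\la(V)}}<\ep,
\]
by (\ref{eq:t}). Combining this with (\ref{eq:Theta}) and (\ref{eq:chain}) proves the proposition.
\end{proof}

We now pass from $B$ to $G$. In case (I), the resulting bound holds for every action, CPE or not.

\begin{thm}\label{thm:bound}
Assume that we are in case {\rm(I)}, or that we are in case {\rm(II)} and $\Pi_*$ is trivial. For every partition $P$ and $\ep>0$ there is a compact $K\subset G$ such that all finite $K$-separated sets $F\subset G$ satisfy
\[
H(P^F)\geq|F|\,\big(H(P|\Pi_*)-5\ep\big).
\]
\end{thm}

\begin{proof}
Write $G=BD$ with $D$ compact. There is a finite set $D_0\subset D$ such that for each $d\in D$ some $d'\in D_0$ satisfies $H(P_{d'}|P_d)<\ep$. Apply Proposition \ref{prop:B} to the partition $P^{D_0}$. We get a compact set $K_0\subset B$, which we may assume contains $1$. Put $K=D^{-1}K_0D$.

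Let $F$ be $K$-separated, and write $f=b_fd_f$ with $b_f\in B$ and $d_f\in D$. The elements $b_f$ are distinct and form a $K_0$-separated set. Since $P_f=(P_{d_f})_{b_f}$,
\[
H(P^F)\geq H\Big(\bigvee_{f\in F}(P_{d_f'})_{b_f}\Big)-\ep|F|\geq\sum_{f\in F}H(P_{d'_f}|\Pi_*)-5\ep|F| .
\]
Under our assumptions $\Pi_*$ is $G$-invariant, so each term of the sum equals $H(P|\Pi_*)$.
\end{proof}

Case (I) of Theorem \ref{thm:bound} proves the first part of Theorem \ref{thm:main}. Case (II) proves the `if' direction of Theorem \ref{thm:criterion}. Conversely, if the action of $G$ is uniformly mixing, then so is its restriction to the closed subgroup $N$. As $N$ is amenable and unimodular, this restriction is CPE by Proposition \ref{prop:amenable}. This completes the proof of Theorem \ref{thm:criterion}.

\subsection{The Spectrum}

From now on, $G$ is any non-compact unimodular group acting on $X$, and $\Pi=\Pi(G)$.

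Let $f=(f_1,\dots,f_M)\in L_2(X)^M$. For $\Phi\in C_c(G)^M$ write $\pi(\Phi)f=\sum_j\pi(\Phi_j)f_j$. Let $\cW$ be the closure in $L_2(G)^M\oplus L_2(X)$ of the set of pairs $(\Phi,\pi(\Phi)f)$, and put
\[
\cN_f=\{\Phi\mid(\Phi,0)\in\cW\},\qquad\cS_f=\{\xi\mid(0,\xi)\in\cW\}.
\]
Let $\cH_f$ be the closed invariant subspace generated by $f_1,\dots,f_M$. All these spaces are $G$-invariant, where $G$ acts on $L_2(G)$ by left translation.

\begin{lem}\label{lem:graph}
The representations of $G$ on $L_2(G)^M\ominus\cN_f$ and on $\cH_f\ominus\cS_f$ are isomorphic.
\end{lem}

\begin{proof}
The coordinate projections map $\cW\ominus(\cN_f\oplus\cS_f)$ into these two spaces. Both maps are equivariant and one-to-one, and both have dense range. Their polar decompositions give unitary isomorphisms.
\end{proof}

\begin{prop}\label{prop:embed}
The representation of $G$ on $L_2(X)\ominus L_2(\Pi)$ embeds in $L_2(G)^{\oplus\infty}$.
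\end{prop}

\begin{proof}
Write $L_2(X)=\cH'\oplus\cH''$, where $\cH'$ embeds in $L_2(G)^{\oplus\infty}$ and no non-zero subrepresentation of $\cH''$ embeds in $L_2(G)$. It is enough to show that every $f\in\cH''$ is $\Pi$-measurable.

Apply Lemma \ref{lem:graph} with $M=1$. It gives $\cH_f=\cS_f$, so $(0,f)\in\cW$. This means that there are $\phi_n\in C_c(G)$ with $\|\phi_n\|_2\to0$ and $\pi(\phi_n)f\to f$.

Round $f$ at random:
\[
\be(x,\theta)=\lfloor\operatorname{Re}f(x)+\theta\rfloor+i\lfloor\operatorname{Im}f(x)+\theta\rfloor .
\]
Then $\int_0^1\be(x,\theta)\,d\theta=f(x)$. The variable $\be$ takes values in $\bZ[i]$ and has a finite second moment, so $H(\be)<\infty$. Use $\be$ as the mark on a Poisson process of intensity $t$. The rate is at most $tH(\be)$. By (\ref{eq:variance}), the observable function
\[
\frac1t\sum_{(g,\theta)\in y}\phi_n(g)\,\be(g^{-1}x,\theta)
\]
is at distance $\|\phi_n\|_2\|\be\|_2/\sqrt t$ from $\pi(\phi_n)f$. So these functions converge to $f$. Since $t$ is arbitrary, $f\in L_2(\Pi)$.
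\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm:main}]
Let $\cM$ be the commutant of the left regular representation. It is the von Neumann algebra generated by the right translations, and since $G$ is unimodular it has a Plancherel trace $\tau$; see \cite{T} for this and for the comparison of projections. The commutant of $L_2(G)^{\oplus\infty}$ is $\cM\otimes B(\ell_2)$, with the trace $\tau\otimes\Tr$. By Proposition \ref{prop:embed} and the CPE assumption, $L_2(X)\ominus\bC$ is isomorphic to the range of a projection $q$ in this algebra.

If $q$ is properly infinite and has central support $1$, then it is equivalent to $1$, and we are done. Suppose not. Then $zq$ is finite, possibly zero, for some non-zero central projection $z\in\cM$. After decreasing $z$ we may assume that $(\tau\otimes\Tr)(zq)<\infty$. We shall construct a non-constant $\Pi$-measurable function, contradicting CPE.

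\medskip
{\em A bound on kernels.} Choose $\phi_0\in C_c(G)$ such that $\zeta=z\phi_0$ is non-zero. For positive $a\in\cM$, right convolution by $a^{1/2}\phi_0$ is the composition of $a^{1/2}$ and right convolution by $\phi_0$. Hence $\langle a\phi_0,\phi_0\rangle\leq\|\phi_0\|_1^2\,\tau(a)$.

For any $M$ and any $f\in L_2(X)^M$, let $p=(p_{ij})$ be the projection of $L_2(G)^M$ onto the orthogonal complement of $\cN_f$. It is a matrix with entries in $\cM$. By Lemma \ref{lem:graph}, its range embeds in $L_2(X)$. As $G$ is not compact, this range has no invariant vectors, so $p$ is equivalent to a subprojection of $q$. Writing $e_1,\dots,e_M$ for the standard basis of $\bC^M$, we get
\begin{equation}\label{eq:dimension}
\sum_{i=1}^M\|p(\zeta e_i)\|^2=\sum_{i=1}^M\langle zp_{ii}\phi_0,\phi_0\rangle\leq\|\phi_0\|_1^2\,(\tau\otimes\Tr)(zq)=:D .
\end{equation}
The constant $D$ is finite and does not depend on $M$ or $f$.

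\medskip
{\em The function.} Choose a compact symmetric neighborhood $V$ of $1$ such that the continuous function $a=\zeta*1_V\in L_2(G)$ is non-zero. The action is free, so there are a Borel set $S\subset X$ and a finite non-zero measure $\mu$ on $S$, such that the action map $V\times S\to X$ is one-to-one and carries $\la\times\mu$ to $m|_{VS}$; see \cite{FHM} and \cite[Section 2.1]{Av}. The measure $\mu$ has no atoms, because $G$ is not compact. We may therefore shrink $S$ so that
\begin{equation}\label{eq:small.S}
0<\mu(S)\|a\|_2^2<\tfrac14\sup|a|^2 .
\end{equation}

Let $\Lambda(x)=\{g\in G\mid g^{-1}x\in S\}$. For $b\in L_2(G)$ put
\[
R_b(x)=\Big(\sum_{g\in\Lambda(x)}|b(g)|^2\Big)^{1/2}.
\]
By invariance of $m$, we have $\|R_b\|_2^2=\mu(S)\|b\|_2^2$. Also $|R_b-R_{b'}|\leq R_{b-b'}$. If $x\in gS$ then $R_a(x)\geq|a(g)|$, so $R_a\geq\frac12\sup|a|$ on a set of positive measure. By (\ref{eq:small.S}), $R_a$ is not constant. We show that it is $\Pi$-measurable.

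\medskip
{\em Coloring the cross-section.} Let $M$ be large. Choose $\phi\in C_c(G)$ with $\|\phi-\zeta\|_2^2\leq1/M$, and put $b=\phi*1_V$. Given a measurable map $c:S\to\{\pm e_1,\dots,\pm e_M\}$, define $f=(f_1,\dots,f_M)$ by $f(vs)=c(s)$ for $v\in V$ and $s\in S$, and by $f=0$ outside $VS$. Let $\mathbf u=(\pi(\phi)f_1,\dots,\pi(\phi)f_M)$. Then
\[
\mathbf u(x)=\sum_{g\in\Lambda(x)}b(g)\,c(g^{-1}x).
\]

Join two distinct points $s,s'\in S$ if $s'\in(\supp b)^{-1}(\supp b)\,s$. This Borel graph is locally finite, so $S$ can be divided into countably many Borel pieces, none of which contains two adjacent points \cite{KST}. We may take all the pieces to have very small measure. Let $c$ be constant on each piece, with independent and uniformly distributed values.

For a fixed $x$, the vectors $c(g^{-1}x)$ with $g\in\Lambda(x)\cap\supp b$ are independent. Their inner products, over distinct unordered pairs, are orthogonal random variables of mean $0$ and variance $1/M$. Hence
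\[
\bE\,\big|\,|\mathbf u(x)|^2-R_b(x)^2\big|\leq\sqrt{2/M}\;R_b(x)^2 .
\]
By Markov's inequality, with probability at least $\frac12$,
\begin{equation}\label{eq:norm}
\big\|\,|\mathbf u|-R_b\big\|_2^2\leq\big\|\,|\mathbf u|^2-R_b^2\big\|_1\leq2\sqrt{2/M}\;\mu(S)\|b\|_2^2 .
\end{equation}
The expectation of $m(f_j\neq0)$ is $m(VS)/M\leq1/M$. If the pieces are small enough, Chebyshev's inequality shows that with probability greater than $\frac12$,
\begin{equation}\label{eq:colors}
m(f_j\neq0)\leq2/M\qquad\text{for all }j.
\end{equation}
Fix a map $c$ that satisfies both (\ref{eq:norm}) and (\ref{eq:colors}). Since $\|b-a\|_2\leq\la(V)/\sqrt M$, we see that $|\mathbf u|\to R_a$ in $L_2(X)$ as $M\to\infty$.

\medskip
{\em Sampling.} Let $p$ be the projection associated with this $f$. The vector $(1-p)(\phi e_i)$ lies in $\cN_f$. So there is $\Psi^i\in C_c(G)^M$ with
\[
\|\Psi^i-(1-p)(\phi e_i)\|\leq1/M,\qquad\|\pi(\Psi^i)f\|_2\leq1/M .
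\]
Put $\Phi^i=\phi e_i-\Psi^i$. Then the function $(\pi(\Phi^1)f,\dots,\pi(\Phi^M)f)$ is within $1/\sqrt M$ of $\mathbf u$ in $L_2$. Moreover $\|\Phi^i\|\leq\|p(\zeta e_i)\|+\|\phi-\zeta\|_2+1/M$, so (\ref{eq:dimension}) gives
\[
\sum_{i=1}^M\|\Phi^i\|^2\leq3(D+2).
\]

Take a Poisson process $y$ of intensity $t=1/\sqrt M$, and mark the point $(g,\theta)$ by $f(g^{-1}x)$. This code has rate at most $\log(2M+1)/\sqrt M$. The functions
\[
\hat u_i=\frac1t\sum_{(g,\theta)\in y}\ \sum_{j=1}^M\Phi^i_j(g)\,f_j(g^{-1}x)
\]
are observable, and the mean of $\hat u_i$ given $x$ is $\pi(\Phi^i)f(x)$. The functions $f_j$ have disjoint supports and take the values $0$ and $\pm1$. Therefore (\ref{eq:variance}) and (\ref{eq:colors}) give
\[
\sum_{i=1}^M\|\hat u_i-\pi(\Phi^i)f\|_2^2=\frac1t\sum_{i,j}\|\Phi^i_j\|_2^2\;m(f_j\neq0)\leq\frac{6(D+2)}{\sqrt M}.
\]
As $M\to\infty$, the rates of these codes tend to $0$, and the $L_2$ distance from the observable function $(\sum_i|\hat u_i|^2)^{1/2}$ to $R_a$ tends to $0$. So $R_a$ is $\Pi$-measurable, which is the desired contradiction.
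\end{proof}

\begin{rem}
For amenable groups, uniform mixing is equivalent to CPE. For $\SL_2(\bR)$ it is strictly weaker. In a unitary representation without invariant vectors, the horocycle subgroup has absolutely continuous spectrum. The horocycle flow of the associated Gaussian action is then a factor of a white noise, hence a Kolmogorov flow. By Theorem \ref{thm:criterion}, every ergodic Gaussian action of $\SL_2(\bR)$ is uniformly mixing. A complementary series representation does not embed in $L_2(G)^{\oplus\infty}$, so by Proposition \ref{prop:embed} its Gaussian action is not CPE.
\end{rem}

\end{document}
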